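\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}

\title{Blow up of Small Solutions to Hyperbolic Systems of Conservation
Laws in Two and Three Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the hyperbolic system of conservation laws
\[
\p_tU+\sum_{j=1}^n\p_jf_j(U)=0,\qquad (t,x)\in(0,\infty)\times\R^n,\quad n=2,3,
\]
with smooth compactly supported data of size $\e$. We assume that the system
has a strictly convex entropy and that, in at least one direction, its fastest
wave is simple, genuinely nonlinear and has a curved front.

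We prove that whenever the data excite this wave, the solution cannot stay
smooth and in a fixed neighbourhood of zero for all time. Its life span is at
most $\exp((\tau_*+o(1))/\e)$ for $n=3$ and $(\tau_*+o(1))^2/(4\e^2)$ for $n=2$,
where $\tau_*$ is the explicit breaking time of the asymptotic Burgers equation.
No symmetry, sign or nondegeneracy condition is imposed on the data. The result
applies to nonlinear elastic waves and to ideal magnetohydrodynamics.
\end{abstract}

\section{Introduction}

We consider the breakdown of small smooth solutions of the Cauchy problem
\begin{equation}\label{1.1}
\left\{\begin{array}{l}
\p_tU+\sum_{j=1}^n\p_jf_j(U)=0,\qquad t>0,\quad x\in\R^n,\quad n=2,3,\\[1mm]
U(0,x)=\e U_0(x)+o(\e),
\end{array}\right.
\end{equation}
where $U$ takes values in $\R^N$ and the $f_j$ are smooth near $U=0$. The data
are smooth and supported in $\{|x|\le R\}$, and $o(\e)$ is meant in every $C^k$
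norm. Our first assumption is the existence of a convex entropy.

\medskip\noindent
(H1) There are smooth functions $\eta,q_1,\dots,q_n$ near $U=0$ such that
$Dq_j=D\eta\,Df_j$ and $D^2\eta(0)>0$.
\medskip

After a linear change of the unknown we have $D^2\eta(0)=I$, and the matrices
$A_j=Df_j(0)$ are then symmetric. Let $\lambda(\nu)$ be the largest eigenvalue of
$A(\nu)=\sum\nu_jA_j$. It is convex and positively homogeneous of degree one.
Where it is simple, let $r(\nu)$ be a unit eigenvector and put
\[
\kappa(\nu)=r\cdot\sum_j\nu_jD^2f_j(0)(r,r),\qquad
d(\nu)=\det\big(D^2\lambda(\nu)|_{\nu^\perp}\big).
\]
Our second assumption involves a single direction.

\medskip\noindent
(H2) For some unit vector $\nu_0$, the eigenvalue $\lambda(\nu_0)$ is simple,
$\kappa(\nu_0)\ne0$ and $d(\nu_0)\neq0$.
\medskip

\noindent
Here $\kappa\ne0$ is genuine nonlinearity, and $d\neq0$ says that the front is
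curved. Nothing is required of the slower waves.

In one space dimension the problem is classical. John \cite{J74} proved in 1974
that small compactly supported data lead to blow up for every genuinely
nonlinear, strictly hyperbolic system. Liu \cite{Liu} allowed linearly degenerate
families, and H\"ormander \cite{H87} found the limit of $\e T(\e)$, where $T(\e)$
is the life span.

In two and three dimensions a comparable theory exists for a scalar quasilinear
wave equation. John \cite{J81} obtained the first blow up results in three
dimensions. John \cite{J87} and H\"ormander \cite{H87} bounded the life span from
below by the breaking time of an asymptotic Burgers equation. Alinhac \cite{A99}
showed that this bound is attained under a nondegeneracy condition on the data.
The geometric method of Christodoulou \cite{C07}, developed further in
\cite{CM,Sp16}, does not need that condition.

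Among systems, the compressible Euler equations are the best understood. Sideris
\cite{S85} proved blow up under a sign condition near the front; see Rammaha
\cite{R89} for $n=2$. Alinhac \cite{A93} determined the life span of axisymmetric
plane flows. Shock formation was described in detail in \cite{C07,CM} and, with
vorticity at the shock, in \cite{LS,BSV}; see \cite{ASY} for recent work.

Less is known for other systems. Sideris \cite{S84} treated general systems with
large data, and Speck \cite{Sp18} treated wave systems with several speeds near
plane symmetry. For isotropic elastic waves in three dimensions, John \cite{J88}
and Klainerman and Sideris \cite{KS} proved $T(\e)\ge\exp(c/\e)$. Sideris
\cite{S00} and Agemi \cite{Ag} proved global existence under a null condition.
When that condition fails, blow up is known for radial data \cite{J84}, for large
data \cite{TZ}, and for data built from plane waves \cite{ACY}. For
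magnetohydrodynamics there are results for special classes of data
\cite{R94,ACY2}. As far as we know, it has remained open whether John's theorem
has a counterpart for general systems in two and three dimensions. Even for
elastic waves and magnetohydrodynamics we know of no blow up theorem for small
data with a general profile. We prove such a theorem here for the fastest wave.

Our proof uses a test function, as does the argument of Zhou and Han \cite{ZH} for semilinear wave
equations, which builds on Yordanov and Zhang \cite{YZ}. They integrate the
equation against a solution of the adjoint linear problem with variable
coefficients. The sign of the nonlinearity then gives a differential inequality
for an auxiliary function, with no control of derivatives. For the Euler
equations, Sideris \cite{S85} had used weighted averages in a similar way.

Our argument for \eqref{1.1} differs in two main ways. First, the nonlinearity of a general
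system has no sign. We create one by subtracting a multiple of the entropy from
the auxiliary function. Second, we cut the test function off along a path that
crosses the breaking part of the wave and ends ahead of it, where the solution can
still be computed. This yields the Hopf--Lax inequality \cite{Hopf,Lax} in place
of a Riccati inequality, and it is the source of the exact constant. To compute
the solution ahead of the breaking part we use the approximation scheme of John
and H\"ormander and a weight of the kind introduced by Alinhac \cite{A01}.

The system is only given near $U=0$, so we fix a small $\delta_0>0$. The life span
$T(\e)$ is the supremum of all $T$ such that \eqref{1.1} has a solution with
\[
U\in C([0,T);H^k(\R^n))\ \text{ for all }k,\qquad |U|\le\delta_0 .
\]
The data enter through the Radon transform
\[
\mathcal R(s)=\int_{x\cdot\nu_0=s}r(\nu_0)\cdot U_0\,dS .
\]
With $\kappa=\kappa(\nu_0)$ and $d=d(\nu_0)$ we define
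\begin{equation}\label{1.2}
\Theta(s)=\left\{\begin{array}{ll}
\dfrac{\kappa}{2\pi\sqrt d}\,\mathcal R''(s),&n=3,\\[4mm]
\dfrac{\kappa}{\pi\sqrt{2d}}\displaystyle\int_0^\infty
\mathcal R''(s+s')\,\frac{ds'}{\sqrt{s'}},&n=2,
\end{array}\right.
\qquad\quad \tau_*=\frac1{\max\Theta}.
\end{equation}
The function $\Theta$ does not depend on the sign chosen for $r$.

\begin{theorem}\label{thm1}
Assume {\rm(H1)} and {\rm(H2)}, and let $\delta_0$ be sufficiently small,
depending only on the system and on $\nu_0$. If $\mathcal R\not\equiv0$, then
$0<\tau_*<\infty$ and the following estimates hold.

{\rm(i)} If $n=3$, then
$\displaystyle\limsup_{\e\to0}\,\e\log T(\e)\le\tau_*$.

{\rm(ii)} If $n=2$, then
$\displaystyle\limsup_{\e\to0}\,2\e\sqrt{T(\e)}\le\tau_*$.
\end{theorem}

\begin{remark}
By the continuation principle \cite{M}, at time $T(\e)$ either $\nabla U$ becomes
unbounded or $|U|$ has grown from $O(\e)$ to $\delta_0$. In the second case the
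bound $\|U\|_{L^2}\le C\e$ forces $\|\nabla U\|_{L^\infty}\ge c\,\e^{-2/n}$. Our
proof is by contradiction. It does not decide between the two cases and does not
describe the singularity.
\end{remark}

\begin{remark}
The constant cannot be improved in general. For the isentropic Euler equations
with irrotational data, the infimum of $\tau_*$ over $\nu_0$ is the constant in
the lower bound of \cite{J87,H87}. We claim no lower bound for general systems,
since a slower wave may break first.
\end{remark}

We apply the theorem to two physical systems. The first is the system of
isotropic elastic waves
\begin{equation}\label{1.3}
\p_t^2u=\dv\big(DW(\nabla u)\big),\qquad (u,\p_tu)|_{t=0}=\e(u_0,u_1).
\end{equation}
Up to null Lagrangians, which do not affect the equation, the stored energy is
\[
W(G)=\tfrac12c_2^2|G|^2+\tfrac12(c_1^2-c_2^2)(\operatorname{tr}G)^2
+W_3(G)+O(|G|^4),\qquad c_1>c_2>0,
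\]
with $W_3$ cubic. By isotropy, $W_3(\nu\otimes\nu)$ is constant for $|\nu|=1$. Its
vanishing is the null condition of \cite{S00,Ag}. The second system is ideal
magnetohydrodynamics in $\R^3$,
\begin{equation}\label{1.4}
\left\{\begin{array}{l}
\p_t\rho+\dv(\rho v)=0,\\
\rho(\p_tv+v\cdot\nabla v)+\nabla p(\rho)=(\operatorname{curl}B)\times B,\\
\p_tB=\operatorname{curl}(v\times B),\qquad \dv B=0,\\
(\rho,v,B)|_{t=0}=(1,0,\bar B)+\e(\sigma_0,v_0,b_0),
\end{array}\right.
\end{equation}
where $\bar B\ne0$ is constant, $p'(1)=1$ and $p''(1)\ge0$. The functions
$u_0,u_1,\sigma_0,v_0,b_0$ are in $C_0^\infty$. Life spans are defined as above,
with $U=(\p_tu,\nabla u)$ and $U=(\rho-1,\rho v,B-\bar B)$ respectively.

\begin{theorem}\label{thm2}
The following hold with $\delta_0,c,C>0$ independent of $\e$, for all small $\e$.

{\rm(i)} Suppose that $W_3(\nu\otimes\nu)\ne0$ and that $\dv u_0$ and $\dv u_1$ do
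not both vanish identically. Then the life span of \eqref{1.3} satisfies
\[
\exp(c/\e)\le T(\e)\le\exp(C/\e)\quad(n=3),\qquad\quad
T(\e)\le C\e^{-2}\quad(n=2).
\]

{\rm(ii)} Suppose that the data of \eqref{1.4} excite the fast magnetosonic wave,
that is, $\mathcal R\not\equiv0$ for some $\nu_0$ not parallel to $\bar B$. This
holds, for instance, if $\int\sigma_0\,dx\ne0$. Then $T(\e)\le\exp(C/\e)$.
\end{theorem}

Section 2 contains the preliminary lemmas, including the construction of the test
function. Theorem \ref{thm1} is proved in Section 3 and Theorem \ref{thm2} in
Section 4.

\section{Preliminaries}

We start with an elementary fact about the Burgers equation
$w_\tau=\kappa ww_\xi$. Shortly after the first breaking, the Hopf--Lax formula
disagrees with the classical solution at some point where the latter is still
regular.

\begin{lemma}\label{lem1}
Let $\kappa>0$. Let $F\in C^\infty(\R)$ vanish near $-\infty$, and suppose that
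$\sup\kappa F'=1/\tau_*\in(0,\infty)$. Put
$\Phi(\alpha)=\int_{-\infty}^\alpha F$. For almost every $\tau_1>\tau_*$ there are
$\alpha_1<\alpha_2$ such that $1-\kappa\tau_1F'>0$ on $(-\infty,\alpha_1]$ and,
with $\xi_1=\alpha_1-\kappa\tau_1F(\alpha_1)$,
\begin{equation}\label{2.1}
\Phi(\alpha_1)-\frac{\kappa\tau_1}2F(\alpha_1)^2
<\Phi(\alpha_2)-\frac{(\alpha_2-\xi_1)^2}{2\kappa\tau_1}.
\end{equation}
\end{lemma}

\begin{proof}
By Sard's theorem we may assume that $1/\tau_1$ is a regular value of $\kappa F'$.
Let $X(\alpha)=\alpha-\kappa\tau_1F(\alpha)$. The derivative $X'$ equals $1$ near
$-\infty$ and is negative somewhere. At its first zero $\alpha_*$ we have
$X''\ne0$, so $X$ has a strict local maximum there. Hence
\[
\int_{\alpha_1}^{\alpha_2}\big(X(\alpha_1)-X(\alpha)\big)\,d\alpha>0
\]
when $\alpha_1=\alpha_*$ and $\alpha_2$ is slightly larger. By continuity the same
is true for some $\alpha_1<\alpha_*$. The function
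$J(\alpha)=\Phi(\alpha)-(\alpha-\xi_1)^2/(2\kappa\tau_1)$ satisfies
$\kappa\tau_1J'=X(\alpha_1)-X(\alpha)$. Thus $J(\alpha_1)<J(\alpha_2)$, which is
\eqref{2.1}.
\end{proof}

Next we list the properties of the system that will be used. We write
$f_\nu=\sum\nu_jf_j$, and likewise $q_\nu$ and $\mathcal A_\nu$. The solution
satisfies three equations with smooth coefficients.

\medskip\noindent
(S1) $\p_tU+\sum\p_jf_j(U)=0$, where $f_j=A_jU+O(|U|^2)$ and $A_j$ is symmetric.

\smallskip\noindent
(S2) $\p_t\eta(U)+\sum\p_jq_j(U)=0$, where $\eta=\frac12|U|^2+O(|U|^3)$ and
$q_j=\frac12A_jU\cdot U+O(|U|^3)$.

\smallskip\noindent
(S3) $\p_tU+\sum\mathcal A_j(U)\p_jU=0$, where $\mathcal A_j(0)=A_j$. There is a
symmetric $S(U)$ with $S(0)=I$ such that all $S\mathcal A_j$ are symmetric.
Moreover $\frac{d}{ds}\,r\cdot\mathcal A_\nu(sr)r|_{s=0}=\kappa(\nu)$ for $\nu$
near $\nu_0$.
\medskip

Under (H1) these hold with $\mathcal A_j=Df_j$ and $S=D^2\eta$, after we subtract
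the affine part of $\eta$ and adjust $f_j$ and $q_j$ accordingly. The proof of
Theorem \ref{thm1} uses only (S1)--(S3) and (H2). We denote by $U_L$ the solution
of $\p_tU_L+\sum A_j\p_jU_L=0$ with data $U_0$.

\begin{lemma}\label{lem2}
If $\delta_0$ is small, then $\|U(t)\|_{L^2}\le C\e$ for $t<T(\e)$. For every
$\nu\neq0$, both $U$ and $U_L$ vanish where $x\cdot\nu>\lambda(\nu)t+R|\nu|$. For
fixed $T_0$ and $k$, we have $\e^{-1}U\to U_L$ in $C([0,T_0];H^k)$ as $\e\to0$.
\end{lemma}

\begin{proof}
The first claim follows from the conservation of $\int\eta(U)\,dx$. For the
second, which is due to Sideris \cite{S84}, write (S3) as
$\p_tU+\sum A_j\p_jU=O(|U||\nabla U|)$. Let $I(t)$ be the integral of $|U|^2$ over
the half space in question. Since $A(\nu)\le\lambda(\nu)$, we get
$I'\le C\|\nabla U\|_{L^\infty}I$, and $I(0)=0$. The same argument applies to
$U_L$. The last claim is part of the local theory of symmetric hyperbolic systems
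\cite[Chapter 2]{M}.
\end{proof}

We now introduce coordinates adapted to the front. Choose the sign of $r$ so that
$\kappa(\nu_0)>0$. Rotate so that $\nu_0=(1,0,\dots,0)$, and write $x=(x_1,x')$.
Passing to the frame that moves with velocity $\nabla\lambda(\nu_0)$ preserves
(S1)--(S3) and does not change $\kappa$, $d$ or $\mathcal R$. So we may assume
$\nabla\lambda(\nu_0)=0$, and then $\lambda(\nu_0)=0$.

The Hessian $H$ of $z\mapsto\lambda(1,z)$ at $z=0$ is positive definite, with
determinant $d$. Hence $y=\nabla_z\lambda(1,z)$ has a smooth inverse $z(y)$ for
$|y|\le y_*$. The components of $y$ and $z$ are indexed by $j=2,\dots,n$, and from
now until the end of Section 3 sums over $j$ have this range. We put
$\nu=(1,z(y))$ and regard $\lambda$, $r$ and $\kappa$ as functions of $y$. We take
$y_*$ so small that $|\nu|\le2$, $\lambda$ is simple and $\kappa>0$. The function
$g(y)=\lambda-z\cdot y$ satisfies
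\[
\nabla g=-z,\qquad g(y)=-\tfrac12H^{-1}y\cdot y+O(|y|^3).
\]
For $t\ge1$ define
\begin{equation}\label{2.2}
y=\frac{x'}t,\qquad \xi=tg(y)-x_1=\lambda t-\nu\cdot x,
\end{equation}
\[
m=\frac{n-1}2,\qquad \theta(t)=\e t^{-m},\qquad \tau(t)=\int_1^t\theta(s)\,ds .
\]
Thus $\tau=\e\log t$ if $n=3$, and $\tau=2\e(\sqrt t-1)$ if $n=2$. By Lemma
\ref{lem2}, $U$ and $U_L$ vanish for $\xi\le-2R$. We have
$dx=t^{2m}\,d\xi\,dy$, and the derivatives $\p_t$, $\p_{x_1}$, $\p_{x_j}$ become
\begin{equation}\label{2.3}
\p_t+\lambda\p_\xi-t^{-1}y\cdot\p_y,\qquad -\p_\xi,\qquad
-z_j\p_\xi+t^{-1}\p_{y_j}.
\end{equation}

Put $P=\lambda I-A(\nu)$ and $A_j^y=A_j-y_jI$. Then $P\ge0$, and its kernel is
spanned by $r$. First order perturbation theory gives
$r\cdot A_jr=\p\lambda/\p z_j=y_j$. From this identity and its derivative in $y_j$
we obtain
\begin{equation}\label{2.4}
r\cdot A_j^yr=0,\qquad \sum_j r\cdot A_j^y\,\p_{y_j}r=m .
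\end{equation}

Let $\Omega(y)$ be a smooth orthogonal matrix with first column $r$. We split
vectors as $Y=(Y_1,Y')$ and write $\mathbf e_1=(1,0,\dots,0)\in\R^N$. If
$U_L=t^{-m}\Omega V_L$, then $\mathcal L_0V_L=0$, where
\[
\mathcal L_0=\p_t+\hat P\p_\xi+t^{-1}\Big(\sum_j\hat A_j\p_{y_j}+\hat C\Big),
\]
\[
\hat P=\Omega^TP\Omega,\qquad \hat A_j=\Omega^TA_j^y\Omega,\qquad
\hat C=\sum_j\Omega^TA_j^y\p_{y_j}\Omega-mI .
\]
These matrices depend only on $y$. By \eqref{2.4}, for some $c_0>0$,
\begin{equation}\label{2.5}
\hat P=\operatorname{diag}(0,P'),\qquad P'\ge c_0I,\qquad
(\hat A_j)_{11}=\hat C_{11}=0 .
\end{equation}
For a multi-index $\mu$ put $Y^\mu=\p_{\xi,y}^\mu Y$, and let
$|Y|_k^2=\sum_{|\mu|\le k}|Y^\mu|^2$.

\begin{lemma}\label{lem3}
{\rm(a)} For each $k$ there are $M,C>0$ such that every smooth $Y$ satisfies
\begin{align}
\sum_{|\mu|\le k}&\Big\{\p_t\big(e^{-M\xi}|Y^\mu|^2\big)
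+\p_\xi\big(e^{-M\xi}\hat PY^\mu\cdot Y^\mu\big)
+\frac1t\sum_j\p_{y_j}\big(e^{-M\xi}\hat A_jY^\mu\cdot Y^\mu\big)\Big\}\nonumber\\
&\le e^{-M\xi}\Big(-2|Y'|_k^2+Ct^{-2}|Y|_k^2
+2\sum_{|\mu|\le k}(\mathcal L_0Y)^\mu\cdot Y^\mu\Big).\label{2.6}
\end{align}

{\rm(b)} If $\mathcal M$ is a symmetric matrix with $\|\mathcal M\|\le c_0/2$ and
$\mathcal M_{11}\ge2\|\mathcal M\|^2/c_0$, then $\hat P+\mathcal M\ge0$.
\end{lemma}

\begin{proof}
(a) The left side of \eqref{2.6} is $e^{-M\xi}$ times the sum over $\mu$ of
\[
2(\mathcal L_0Y)^\mu\cdot Y^\mu-2[\p^\mu,\mathcal L_0]Y\cdot Y^\mu
-M\hat PY^\mu\cdot Y^\mu
+\frac1t\Big(\sum_j\p_{y_j}\hat A_j-2\hat C\Big)Y^\mu\cdot Y^\mu .
\]
By \eqref{2.5}, the commutators with $\hat P\p_\xi$ contribute at most
$C|Y'|_k^2$. Every term with a factor $1/t$ involves a matrix whose $(1,1)$ entry
vanishes. Such terms are therefore at most
\[
Ct^{-1}|Y'|_k|Y|_k\le|Y'|_k^2+Ct^{-2}|Y|_k^2 .
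\]
These constants do not depend on $M$, while the terms containing $M$ add up to at
most $-Mc_0|Y'|_k^2$. It remains to take $M$ large.

(b) We have
\[
(\hat P+\mathcal M)Y\cdot Y\ge\mathcal M_{11}Y_1^2-2\|\mathcal M\||Y_1||Y'|
+\tfrac12c_0|Y'|^2\ge0 .\qedhere
\]
\end{proof}

We shall integrate \eqref{2.6} over regions
\[
D_t=\{(\xi,y):\ |y|\le y_0,\ \xi\le\beta(t,y)\},\qquad
\text{where }\beta<-2R\text{ for }|y|=y_0 .
\]
If $Y=0$ for $\xi\le-2R$, the left side of \eqref{2.6} integrates to
\begin{equation}\label{2.7}
\frac d{dt}\int_{D_t}e^{-M\xi}|Y|_k^2
+\sum_{|\mu|\le k}\int_{\xi=\beta}e^{-M\xi}(\hat P+\mathcal M)Y^\mu\cdot Y^\mu\,dy,
\end{equation}
with $\mathcal M=-\beta_tI-t^{-1}\sum_j\beta_{y_j}\hat A_j$.

The next lemma constructs the radiation field of the fastest wave. For the wave
equation this is Friedlander's radiation field; see \cite{H87}.

\begin{lemma}\label{lem4}
There is a smooth function $F(\xi,y)$ on $\R\times\{|y|\le y_*/2\}$, vanishing for
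$\xi\le-2R$, such that for all $L>0$, all $k$ and all large $t$,
\begin{equation}\label{2.8}
|V_L-F\mathbf e_1|_k\le C_{k,L}\,t^{-1}\qquad\text{for }\xi\le L,\ |y|\le y_*/2 .
\end{equation}
Moreover $\kappa(0)\p_\xi F(\xi,0)=\Theta(-\xi)$. If $\mathcal R\not\equiv0$, then
$\Theta$ attains a positive maximum.
\end{lemma}

\begin{proof}
Take $y_0=y_*$ and $\beta=L+K_0(y_*^2/4-|y|^2)+t^{-1/2}$ with $K_0$ large. Then
$\|\mathcal M\|\le C/t$ and $\mathcal M_{11}=\frac12t^{-3/2}$. By Lemma
\ref{lem3}(b), the boundary term in \eqref{2.7} is nonnegative for large $t$. So
\eqref{2.6} and Gronwall's inequality show that $V_L$ is bounded in
$H^k(\Sigma)$ for every $k$, where $\Sigma=\{\xi\le L,\ |y|\le y_*/2\}$.

It follows that $\p_tV_L'+P'\p_\xi V_L'=O(1/t)$ in every $H^k(\Sigma)$. The
computation of Lemma \ref{lem3}(a), applied to this equation, gives
\[
\frac d{dt}\int_\Sigma e^{-M\xi}|V_L'|_k^2\le-\int_\Sigma e^{-M\xi}|V_L'|_k^2+Ct^{-2}.
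\]
Hence $V_L'=O(1/t)$ in every $H^k(\Sigma)$. By \eqref{2.5}, the first component of
$\mathcal L_0V_L=0$ now gives $\p_t(V_L)_1=O(t^{-2})$. So $(V_L)_1$ has a limit
$F$, and \eqref{2.8} follows from Sobolev's inequality.

To identify $F$, note that $A_1r(0)=0$. Therefore
$\int_{x_1>-a}r(0)\cdot U_L\,dx$ does not depend on $t$, for each $a\in\R$. Lemma
\ref{lem2} with $\nu=(1,t^{-1/2}x'/|x'|)$ shows that $|x'|\le C\sqrt t$ on the
support of $U_L$ in this half space. In the coordinates \eqref{2.2} the half space
is $\xi<a+tg(y)$. Substituting $y=\zeta/\sqrt t$ and letting $t\to\infty$, we find
\begin{align*}
\int_{-\infty}^a\mathcal R(-s)\,ds
&=\iint_{\frac12H^{-1}\zeta\cdot\zeta<a-\xi}F(\xi,0)\,d\xi\,d\zeta\\
&=\frac{(2\pi)^m\sqrt d}{\Gamma(m+1)}\int_{-\infty}^a(a-\xi)^mF(\xi,0)\,d\xi .
\end{align*}
Let $I^\gamma$ be the Riemann--Liouville integral from $-\infty$, and let
$\tilde{\mathcal R}(s)=\mathcal R(-s)$. The last identity reads
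$I^1\tilde{\mathcal R}=(2\pi)^m\sqrt d\,I^{m+1}F(\cdot,0)$, so
\[
F(\cdot,0)=(2\pi)^{-m}d^{-1/2}I^{1-m}\tilde{\mathcal R}' .
\]
Differentiation gives the stated relation with $\Theta$. Both $F(\cdot,0)$ and its
derivative tend to zero at $\pm\infty$. If $\mathcal R\not\equiv0$, then
$F(\cdot,0)\not\equiv0$, so its derivative attains a positive maximum.
\end{proof}

Finally we construct the test function. Let $Q(y)$ be the symmetric matrix defined
by $QU\cdot U=r\cdot D^2f_\nu(0)(U,U)$. Since $Qr\cdot r=\kappa>0$ and $P$ is
positive on $r^\perp$, we can fix $K>0$ such that
\[
Q_K=Q+KP\quad\text{is positive definite for }|y|\le y_* .
\]
Let $\alpha_2,\omega\in\R$, and let $\chi\ge0$ be smooth and supported in
$\{|y|<y_*/2\}$. Define smooth vectors $\ell_1(y),\ell_2(y)\perp r$ by
\[
P\ell_1=Qr-\kappa r,\qquad
P\ell_2=\sum_jA_j^y\,\p_{y_j}(\chi r)-m\chi r .
\]
This is possible because both right sides are orthogonal to $r$, the second by
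\eqref{2.4}. Put
\begin{equation}\label{2.9}
\gamma(t)=\alpha_2-\omega\tau(t),\qquad
\ell=r+\frac{\omega\theta}\kappa\,\ell_1,\qquad
\psi=\chi\ell+\frac{\gamma-\xi}t\,\ell_2 .
\end{equation}

\begin{lemma}\label{lem5}
Let $\delta_0$ be small, depending only on the system and on $\nu_0$. Fix
$\tau_1>0$. For small $\e$, for $t\ge1$ and $\tau(t)\le\tau_1$, the following hold.

{\rm(a)} On $\{-2R\le\xi\le\gamma\}$ we have $|\psi|+|\p_y\psi|\le C$,
$|\p_\xi\psi|\le C/t$, and
\[
\Big|\p_t\psi+P\p_\xi\psi+\frac1t\Big(\sum_jA_j^y\p_{y_j}\psi-m\psi\Big)\Big|
\le C(\theta^2+t^{-2}).
\]

{\rm(b)} For every $U\in\R^N$ with $|U|\le\delta_0$, the quantity
\[
\mathcal B(U)=\ell\cdot\big(f_\nu(U)-(\lambda+\omega\theta)U\big)
-K\big(q_\nu(U)-(\lambda+\omega\theta)\eta(U)\big)
\]
satisfies $\mathcal B(U)\ge-\dfrac{\omega^2\theta^2}{2\kappa}-C\theta^3$.
\end{lemma}

\begin{proof}
(a) The first two bounds are clear. We have $\p_t\psi=O(\theta/t+t^{-2})$ and
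$P\p_\xi\psi=-t^{-1}P\ell_2$. The remaining term equals
$t^{-1}P\ell_2+O(\theta/t+t^{-2})$. Since $\theta/t\le\theta^2+t^{-2}$, the
estimate follows.

(b) By (S1) and (S2),
\[
f_\nu-\lambda U=-PU+\tfrac12D^2f_\nu(0)(U,U)+O(|U|^3),\qquad
q_\nu-\lambda\eta=-\tfrac12PU\cdot U+O(|U|^3).
\]
Put $a=\omega\theta/\kappa$. Apart from terms of size $\theta^2|U|$, the part of
$\mathcal B$ that is linear in $U$ is
\[
-a(\kappa r+P\ell_1)\cdot U=-aQr\cdot U=-aQ_Kr\cdot U .
\]
Completing the square with $\tilde U=U-ar$, we obtain
\[
\mathcal B\ge\tfrac12Q_K\tilde U\cdot\tilde U-\tfrac12\kappa a^2
-C_1|U|^3-C\theta|U|^2-C\theta^2|U|,
\]
where $C_1$ depends only on the system and on $\nu_0$. Now
\[
|U|^3\le2\delta_0|\tilde U|^2+C\theta^2|U|,\qquad
\theta|U|^2+\theta^2|U|\le C\theta|\tilde U|^2+C\theta^3 .
\]
If $\delta_0$ and $\e$ are small, the positive definite form absorbs all the terms
containing $|\tilde U|^2$. This proves (b).
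\end{proof}

\section{The proof of Theorem \ref{thm1}}

Lemma \ref{lem4} shows that $0<\tau_*<\infty$. Both estimates of the theorem say
that $\limsup\tau(T(\e))\le\tau_*$. Suppose that this is false. Apply Lemma
\ref{lem1} to $F(\cdot,0)$ and $\kappa(0)$, choosing $\tau_1$ strictly between
$\tau_*$ and the upper limit. This gives $\alpha_1,\alpha_2,\xi_1$. Define
$T_1=T_1(\e)$ by $\tau(T_1)=\tau_1$. Then $T(\e)>T_1$ along a sequence $\e\to0$,
and we consider only this sequence.

Write $U=\theta\,\Omega V$, so that $V_1=\theta^{-1}r\cdot U$. In \eqref{2.9} take
\[
\omega=\frac{\alpha_2-\xi_1}{\tau_1},\qquad\text{so that }\ \gamma(T_1)=\xi_1 .
\]
Our auxiliary function is
\begin{equation}\label{3.1}
G_0(t)=\frac1\theta\iint_{\xi<\gamma(t)}\big(\psi\cdot U-K\chi\,\eta(U)\big)\,d\xi\,dy .
\end{equation}
We first compute the solution ahead of the breaking part of the wave, which will
determine $G_0(T_1)$. We then bound $G_0(T_1)$ from below by a differential
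inequality, and show that the two results are incompatible.

Let $X(\tau,\alpha,y)=\alpha-\kappa(y)\tau F(\alpha,y)$. The derivative
$\p_\alpha X$ is affine in $\tau$. It equals $1$ if $\tau=0$ or $\alpha\le-2R$. By
Lemma \ref{lem1} and continuity, there are $h,c_*>0$ and $0<y_0<y_*/2$ such that
\begin{equation}\label{3.2}
\p_\alpha X\ge c_*\qquad\text{for }\ \alpha\le\alpha_1+3h,\quad|y|\le y_0,\quad
0\le\tau\le\tau_1 .
\end{equation}
Hence $w(\tau,X(\tau,\alpha,y),y)=F(\alpha,y)$ defines a smooth solution of
\[
\p_\tau w=\kappa w\,\p_\xi w,\qquad w|_{\tau=0}=F,
\]
on $\{\xi\le X(\tau,\alpha_1+3h,y)\}$. It vanishes for $\xi\le-2R$. Define $D_t$
with this $y_0$ and with
\[
\beta(t,y)=X(\tau,\bar\alpha,y)+t^{-1/2},\qquad
\bar\alpha=\alpha_1+2h-\frac{h\tau}{\tau_1}-K_0|y|^2,\qquad\tau=\tau(t).
\]
Here $K_0$ is so large that $\beta<-2R$ for $|y|=y_0$. For large $t\le T_1$, the
function $w$ is defined on $D_t$.

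\begin{lemma}\label{lem6}
Let $E=V-w\mathbf e_1$. There is a constant $C$ such that, for every sufficiently
large $T_0$,
\[
\limsup_{\e\to0}\ \sup_{T_0\le t\le T_1}\|E(t)\|_{H^3(D_t)}^2\le C/T_0 .
\]
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\e$ or $T_0$. The map
$(\xi,y)\mapsto(\xi-\beta,y)$ takes $D_t$ onto a fixed half cylinder and has
uniformly bounded derivatives. So the Sobolev inequalities hold on $D_t$ with
uniform constants. In particular $H^3\subset C^1$, since $n\le3$. We write
$\|\cdot\|$ for the norm of $H^3(D_t)$. By Lemmas \ref{lem2} and \ref{lem4},
\begin{equation}\label{3.3}
\limsup_{\e\to0}\|E(T_0)\|\le C/T_0 .
\end{equation}
We work on an interval $[T_0,T']\subset[T_0,T_1]$ on which $\|E\|\le e_0$. The
constant $e_0\le1$ will be fixed below.

By (S3) and \eqref{2.3}, $V$ satisfies
\[
\big(\mathcal L_0-\theta\mathcal N(V)\big)V=0,\qquad
\mathcal N(V)=N_0\p_\xi+t^{-1}\Big(\sum_jN_j\p_{y_j}+N_*\Big).
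\]
The matrices $N_0,N_j,N_*$ are smooth functions of $(V,y,\theta)$ that vanish at
$V=0$, and
\[
\theta N_0=\Omega^T\big(\mathcal A_\nu(\theta\Omega V)-A(\nu)\big)\Omega .
\]
The last condition in (S3) gives
\begin{equation}\label{3.4}
N_0(w\mathbf e_1,y,\theta)_{11}=\kappa w+O(\theta),
\end{equation}
and this relation may be differentiated in $(\xi,y)$. The matrix
$\hat S=\Omega^TS(U)\Omega$ symmetrizes the coefficients of $\p_\xi$ and
$\p_{y_j}$. It equals $I+O(\theta)$, and its first derivatives in $t,\xi,y$ are
$O(\theta)$; for the $t$ derivative we use the equation.

Put $\mathcal F=(\mathcal L_0-\theta\mathcal N(w\mathbf e_1))(w\mathbf e_1)$. We
have $\hat P\mathbf e_1=0$ and $\p_tw=\theta\kappa w\p_\xi w$. So \eqref{2.5} and
\eqref{3.4} imply
\begin{equation}\label{3.5}
\|\mathcal F_1\|\le C(\theta^2+t^{-2}),\qquad\|\mathcal F'\|\le C(\theta+t^{-1}).
\end{equation}
The error satisfies
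\[
\big(\mathcal L_0-\theta\mathcal N(V)\big)E
=-\mathcal F+\theta\big(\mathcal N(V)-\mathcal N(w\mathbf e_1)\big)(w\mathbf e_1),
\]
and the last term has norm at most $C\theta\|E\|$.

We repeat the computation of Lemma \ref{lem3}(a) for this equation, with $k=3$ and
with the energy
\[
\mathcal E(t)=\sum_{|\mu|\le3}\int_{D_t}e^{-M\xi}\hat SE^\mu\cdot E^\mu ,
\]
which is comparable to $\|E\|^2$. Each new interior term contains a factor
$\theta$. For the new commutators we use the standard estimate
\[
\|[\p^\mu,\mathcal N(V)]E\|_{L^2}\le C\|E\|,
\]
valid because $3>n/2+1$ and $\|V\|\le C$. Altogether the new interior terms are at
most $C\theta\mathcal E+C(\theta^2+t^{-2})$. By \eqref{3.5}, the contribution of
$\mathcal F$ is at most
\[
\int_{D_t}e^{-M\xi}|E'|_3^2+C(\theta^2+t^{-2}),
\]
and the integral is absorbed by the negative term in \eqref{2.6}.

The boundary term has the form given in \eqref{2.7}, where now
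\[
\hat P+\mathcal M=\hat S\Big(\hat P-\theta N_0-\beta_tI
-t^{-1}\sum_j\beta_{y_j}(\hat A_j-\theta N_j)\Big).
\]
Thus $\|\mathcal M\|\le C(\theta+t^{-1})$. Since $\hat P\mathbf e_1=0$ and
$(\hat A_j)_{11}=0$,
\[
\mathcal M_{11}=-\beta_t-\theta(N_0)_{11}+O(\theta^2+t^{-2}).
\]
On $\xi=\beta$ we have, by \eqref{3.2} and \eqref{3.4},
\[
-\beta_t\ge\theta\Big(\kappa F(\bar\alpha,y)+\frac{hc_*}{\tau_1}\Big)+\frac12t^{-3/2},
\qquad
(N_0)_{11}=\kappa F(\bar\alpha,y)+O(e_0+t^{-1/2}+\theta).
\]
Fix $e_0$ small. For large $T_0$ and small $\e$ it follows that
\[
\mathcal M_{11}\ge\frac{hc_*}{2\tau_1}\,\theta+\frac14t^{-3/2}.
\]
By Lemma \ref{lem3}(b), the boundary term is nonnegative. We conclude that
\[
\mathcal E'\le C(\theta+t^{-2})\mathcal E+C(\theta^2+t^{-2}).
\]
Now $\int_1^{T_1}\theta\,dt=\tau_1$ and $\int_1^{T_1}\theta^2\,dt\le\e\tau_1$.
Gronwall's inequality gives
\[
\|E(t)\|^2\le C\big(\|E(T_0)\|^2+\e+T_0^{-1}\big),\qquad T_0\le t\le T' .
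\]
By \eqref{3.3}, the right side is less than $e_0^2/2$ if $T_0$ is large and $\e$
is small. Since $U$ is smooth up to time $T_1$, a continuity argument shows that
we may take $T'=T_1$. The lemma follows.
\end{proof}

The path $\xi=\gamma(t)$ starts behind $D_t$, where we have no bound for the
derivatives of $U$. The next lemma needs none.

\begin{lemma}\label{lem7}
For $1\le t\le T_1$ and small $\e$,
\begin{equation}\label{3.6}
G_0'(t)\ge-\theta\int\frac{\omega^2\chi}{2\kappa}\,dy-C(\theta^2+t^{-2}),
\end{equation}
\begin{equation}\label{3.7}
\Big|G_0(t)-\iint_{\xi<\gamma(t)}\chi V_1\,d\xi\,dy\Big|\le C(\theta+t^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
All integrals are taken over a bounded set of $(\xi,y)$. By Lemma \ref{lem2} and
$dx=t^{2m}d\xi\,dy$, on this set
\begin{equation}\label{3.8}
\iint|U|^2\,d\xi\,dy\le C\theta^2,\qquad\iint|U|\,d\xi\,dy\le C\theta .
\end{equation}
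Since $\psi=\chi r+O(\theta+t^{-1})$, this proves \eqref{3.7}.

By \eqref{2.3}, a conservation law $\p_tu+\dv\mathbf f=0$ takes the form
\[
\p_t(t^{2m}u)+t^{2m}\p_\xi(\lambda u-\nu\cdot\mathbf f)
+t^{2m-1}\sum_j\p_{y_j}(\mathbf f_j-y_ju)=0 .
\]
Multiply (S1) in this form by $\e^{-1}t^{-m}\psi$, and (S2) by
$-\e^{-1}t^{-m}K\chi$. Add the results and integrate over $\{\xi<\gamma\}$. Since
$\gamma'=-\omega\theta$, and $\psi=\chi\ell$ on $\xi=\gamma$, we obtain
\[
G_0'=\frac1\theta\int_{\xi=\gamma}\chi\,\mathcal B(U)\,dy
+\frac1\theta\iint_{\xi<\gamma}\mathcal J\,d\xi\,dy,
\]
where
\begin{align*}
\mathcal J={}&\Big(\p_t\psi-\frac mt\psi\Big)\cdot U
+\p_\xi\psi\cdot(\lambda U-f_\nu)
+\frac1t\sum_j\p_{y_j}\psi\cdot(f_j-y_jU)\\
&+\frac Kt\Big(m\chi\eta-\sum_j\p_{y_j}\chi\,(q_j-y_j\eta)\Big).
\end{align*}
The matrices $P$ and $A_j^y$ are symmetric. So the part of $\mathcal J$ that is
linear in $U$ is the scalar product of $U$ with the expression estimated in Lemma
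\ref{lem5}(a). The rest is $O(|U|^2/t)$. Therefore
\[
|\mathcal J|\le C(\theta^2+t^{-2})|U|+Ct^{-1}|U|^2 .
\]
Together with \eqref{3.8} and Lemma \ref{lem5}(b), this gives \eqref{3.6}.
\end{proof}

We can now finish the proof. By \eqref{3.2},
\[
X(\tau_1,\alpha_1+h,0)>X(\tau_1,\alpha_1,0)=\xi_1 .
\]
Hence, if $\chi$ is supported close enough to $y=0$, the set
$\{\xi\le\xi_1,\ y\in\operatorname{supp}\chi\}$ lies in $D_{T_1}$. Integrating
\eqref{3.6} from $T_0$ to $T_1$ gives
\begin{equation}\label{3.9}
G_0(T_1)\ge G_0(T_0)-\tau_1\int\frac{\omega^2\chi}{2\kappa}\,dy-C(\e+T_0^{-1}).
\end{equation}
Fix $T_0$ and let $\e\to0$. Then $\gamma(T_0)\to\alpha_2$. By \eqref{3.7} and
Lemmas \ref{lem2} and \ref{lem4},
\[
\liminf_{\e\to0}G_0(T_0)\ge\iint_{\xi<\alpha_2}\chi F\,d\xi\,dy-CT_0^{-1}.
\]
By \eqref{3.7} and Lemma \ref{lem6},
\[
\limsup_{\e\to0}G_0(T_1)\le\iint_{\xi<\xi_1}\chi\,w(\tau_1,\xi,y)\,d\xi\,dy
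+CT_0^{-1/2}.
\]
Insert these bounds in \eqref{3.9} and let $T_0\to\infty$. We get
\[
\int\chi(y)\Big[\int_{-\infty}^{\xi_1}w(\tau_1,\xi,y)\,d\xi
-\int_{-\infty}^{\alpha_2}F(\xi,y)\,d\xi
+\frac{(\alpha_2-\xi_1)^2}{2\kappa(y)\tau_1}\Big]dy\ge0 .
\]
This holds for every $\chi\ge0$ supported near $y=0$. The bracket is continuous in
$y$, so it is nonnegative at $y=0$. There the substitution
$\xi=X(\tau_1,\alpha,0)$ gives
\[
\int_{-\infty}^{\xi_1}w\,d\xi
=\int_{-\infty}^{\alpha_1}F\,(1-\kappa\tau_1\p_\alpha F)\,d\alpha
=\Phi(\alpha_1)-\frac{\kappa\tau_1}2F(\alpha_1,0)^2 .
\]
Thus
\[
\Phi(\alpha_1)-\frac{\kappa\tau_1}2F(\alpha_1,0)^2
\ge\Phi(\alpha_2)-\frac{(\alpha_2-\xi_1)^2}{2\kappa\tau_1},
\]
which contradicts \eqref{2.1}. Theorem \ref{thm1} is proved. \qed

\section{The proof of Theorem \ref{thm2}}

(i) With $v=\p_tu$ and $G=\nabla u$, equation \eqref{1.3} gives a system of the
form \eqref{1.1} for $U=(v,G)$, with
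\[
f_\nu=\big(-DW(G)\nu,\ -v\otimes\nu\big),\qquad
\eta=\tfrac12|v|^2+W(G),\qquad q_\nu=-v\cdot DW(G)\nu .
\]
Since $c_1>c_2>0$, (H1) holds. Scalar products of states are now taken with
respect to $D^2\eta(0)$.

Let $|\nu|=1$. A nonzero eigenvalue $\lambda$ of $A(\nu)$, with eigenvector
$(v,G)$, satisfies
\[
G=-\lambda^{-1}v\otimes\nu,\qquad
\lambda^2v=c_2^2v+(c_1^2-c_2^2)(\nu\cdot v)\nu .
\]
So the largest eigenvalue is $c_1|\nu|$, it is simple, and $d\ne0$. The vector $r$
is a multiple of $(\nu,-c_1^{-1}\nu\otimes\nu)$. The quadratic part of $f_\nu$ is
$(-DW_3(G)\nu,0)$. Hence $\kappa$ is a nonzero multiple of
\[
\nu\cdot DW_3(\nu\otimes\nu)\nu=3W_3(\nu\otimes\nu).
\]
Thus (H2) holds in every direction.

Tangential derivatives integrate to zero over a hyperplane. It follows that
$\mathcal R(s)$ is a nonzero multiple of
\[
\int_{x\cdot\nu=s}(\nu\cdot u_1-c_1\dv u_0)\,dS .
\]
Suppose that this vanishes for all $(s,\nu)$. Replacing $(s,\nu)$ by $(-s,-\nu)$,
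we see that both terms vanish separately. The $s$ derivative of the first term is
the Radon transform of $\dv u_1$. Since the Radon transform is injective,
$\dv u_0=\dv u_1=0$, contrary to our assumption. So $\mathcal R\not\equiv0$ in
some direction, and Theorem \ref{thm1} gives the upper bounds.

The lower bound is the theorem of John \cite{J88} and of Klainerman and Sideris
\cite{KS}. It states that for $n=3$ and small $\e$, the solution of \eqref{1.3}
exists, with small first derivatives, up to time $\exp(c/\e)$.

\medskip
(ii) Because of the constraint $\dv B=0$, we check (S1)--(S3) directly. Put
$b=B-\bar B$ and $U=(\rho-1,\rho v,b)$. Up to additive constants, (S1) holds with
\[
f_\nu=\Big(\rho v\cdot\nu,\ \ \rho(v\cdot\nu)v+\big(p+\tfrac12|B|^2\big)\nu-(B\cdot\nu)b,
\ \ (v\cdot\nu)B-(B\cdot\nu)v\Big).
\]
Its linearization is the symmetric matrix given by
\[
A(\nu)(\sigma,v,b)=\big(v\cdot\nu,\ \ (\sigma+\bar B\cdot b)\nu-(\bar B\cdot\nu)b,
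\ \ (v\cdot\nu)\bar B-(\bar B\cdot\nu)v\big).
\]
Define $\Pi$ by $\Pi''=p'(\rho)/\rho$ and $\Pi(1)=\Pi'(1)=0$. Conservation of
energy gives (S2) with
\[
\eta=\tfrac12\rho|v|^2+\Pi(\rho)+\tfrac12|b|^2,\qquad
q=\big(\tfrac12\rho|v|^2+\rho\Pi'(\rho)\big)v+b\times(v\times B).
\]
Indeed, with $\sigma=\rho-1$, the quadratic part of $q_\nu$ is
\[
(\sigma+\bar B\cdot b)(v\cdot\nu)-(b\cdot v)(\bar B\cdot\nu)=\tfrac12A(\nu)U\cdot U .
\]

For (S3), add $(0,b,v)\dv B$ to the left side of (S1). In the variables
$(\rho,v,B)$ the result is the usual nonconservative form of \eqref{1.4}, which is
symmetrized by $\operatorname{diag}(p'/\rho,\rho I,I)$; see \cite{God,M}. The added
term is quadratic, so it does not change $A(\nu)$. It does not change $\kappa$
either. Indeed, the formula for $A(\nu)$ shows that $\nu\cdot b=0$ for every
eigenvector with a nonzero eigenvalue.

Let $c_f^2=1+|\bar B|^2$. The eigenvalues of $A(\nu)$ are $0$,
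$\pm\bar B\cdot\nu$, and the roots of
\[
\lambda^4-c_f^2|\nu|^2\lambda^2+|\nu|^2(\bar B\cdot\nu)^2=0 .
\]
The largest is simple on the connected set $\mathcal S$ of unit vectors not
parallel to $\bar B$. So $\kappa^2$ and $d$ are real analytic on $\mathcal S$.

If $\nu\perp\bar B$, then $r$ is a positive multiple of $(1,c_f\nu,\bar B)$, and
$\kappa$ is a positive multiple of
\[
2c_f^2+p''(1)+|\bar B|^2>0 .
\]
Near such a direction,
\[
\lambda^2=c_f^2|\nu|^2-c_f^{-2}(\bar B\cdot\nu)^2+O\big((\bar B\cdot\nu)^4\big).
\]
The quadratic form on the right is positive definite, so $d>0$ there. By
analyticity, (H2) holds on a dense subset of $\mathcal S$.

The directions in $\mathcal S$ with $\mathcal R\not\equiv0$ form an open set, which
is not empty by assumption. One of them therefore satisfies (H2), and the proof of
Theorem \ref{thm1} gives $T(\e)\le\exp(C/\e)$.

Finally, $\dv b_0=0$ implies $\int b_0\,dx=0$. For $\nu\perp\bar B$, the integral
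$\int\mathcal R\,ds$ is thus a nonzero multiple of
$\int(\sigma_0+c_f\nu\cdot v_0)\,dx$. If $\int\sigma_0\,dx\ne0$, this is nonzero for
at least one of the directions $\pm\nu$. Theorem \ref{thm2} is proved. \qed

\end{document}
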